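\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathsf m}
\newcommand{\kk}{\mathsf k}
\newcommand{\im}{\mathrm i}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Var}{\operatorname{Var}}

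\begin{document}

\title[Frozen metrics and thermal fluctuations of membranes]{Frozen metrics and thermal fluctuations of polymerised membranes: a reconstruction result and an application to anomalous bending rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gibbs measure of a discrete F\"oppl--von K\'arm\'an energy for a two-dimensional membrane in three-dimensional space, whose metric has been frozen by polymerising a fluctuating sheet with a random, arbitrarily weak, spontaneous curvature. At the temperature of polymerisation, whatever its value, we prove that the effective bending rigidity grows at least as a universal power of the wavelength. Hence the thermal fluctuations of the normals are bounded uniformly in the volume, and the membrane has long-range orientational order of glass type.

The proof rests on a reconstruction result for Gaussian surfaces: noisy observations of the metric and of the curvature determine the shape at scale $r$ up to a relative error that decays as a power of $r$.
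\end{abstract}

\maketitle

\section*{Introduction}

At a positive temperature $T$, the height of a thin and nearly horizontal sheet is a random function $w$ of two variables. A fluid sheet only resists bending. Its Fourier coefficient $\hat w(q)$ has variance $T/(\kappa|q|^4)$, where $\kappa$ is the bending rigidity, so that the variance of the slope diverges logarithmically with the size of the sample and there is no orientational order. A polymerised sheet also resists stretching, and is commonly described by an energy of F\"oppl--von K\'arm\'an type,
\begin{equation}\label{fvk}
\int \frac Y2\Big|e(u)+\frac12\nabla w\otimes\nabla w-\gamma\Big|^2+\frac\kappa2\,|\nabla^2w-\omega|^2\,\mathrm dx\,.
\end{equation}
Here $e(u)$ is the symmetrised gradient of the in-plane displacement, while $\gamma$ and $\omega$ are the preferred strain and curvature. For $\gamma=\omega=0$, Nelson and Peliti \cite{NP} predicted that the nonlinear term replaces $\kappa$ by an effective rigidity
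\begin{equation}\label{anomalous}
\kappa_R(q)\sim|q|^{-\eta}\,,\qquad\eta>0\,.
\end{equation}
The slope then has bounded fluctuations, although the system is two-dimensional and the interactions have short range. This \emph{anomalous elasticity} has since been investigated by renormalisation group and self-consistent methods, see \cite{AL,LR1} and the account in \cite{LR3}.

The process of polymerisation leaves a random metric in the sheet. Prompted by experiments on vesicles \cite{MBB}, Radzihovsky and Le Doussal \cite{RL,LR2} predicted glassy phases, in which the normals freeze in a random pattern; we refer to \cite{Mo} for a recent review. Ko\v smrlj and Nelson \cite{KN1,KN2} considered metrics induced by a random graph. When this graph is a snapshot of a fluid sheet, which is the case of rapid polymerisation, they predicted \eqref{anomalous} with $\eta=1$.

To our knowledge, neither the divergence of $\kappa_R$ nor orientational order has been proven for the Gibbs measure of \eqref{fvk}, with or without disorder. The closest rigorous results concern crystals deformed within their own dimension. Those of \cite{HMR,Au}, which build on \cite{MR}, rely on the rigidity estimate of \cite{FJM}, and there is no such estimate for a sheet that can bend out of its plane. In \cite{BCHMR} the linearised rotational symmetry is shown to be broken in a three-dimensional solid.

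Our aim is to establish both phenomena for a rapidly polymerised membrane. We discretise \eqref{fvk} on the triangular lattice, with springs on the bonds and hinges between adjacent triangles as in \cite{SN}. The disorder is generated in the spirit of the theory of vulcanisation of Deam and Edwards \cite{DE}. The spontaneous curvature $\omega$ is a white noise of variance $\Delta>0$. A shape $h$ is sampled from the fluid sheet at temperature $T$, and the springs are then attached, their rest lengths being those of $h$ up to thermal errors. The membrane so obtained is kept at temperature $T$.

We prove (Theorem \ref{thm:rigidity}) that there is an absolute constant $\eta>0$ such that, for all positive $\kappa$, $Y$, $T$ and $\Delta$,
\begin{equation}\label{main}
\kappa_R(q)\ge c\,|q|^{-\eta}\,,
\end{equation}
where $c>0$ is independent of $q$ and of the size of the sample, and $\kappa_R$ is defined through the thermal variance of $\hat w(q)$ averaged over the disorder. It follows that the slope has bounded thermal variance and long-range order in the sense of Edwards and Anderson (Corollary \ref{cor:order}). If either $Y$ or $\Delta$ vanishes, then $\kappa_R=\kappa$.

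With this choice of the disorder, the Gibbs measure is the conditional law of $h$ given the frozen data. This is the familiar Bayesian property of the Nishimori line \cite{Ni,Iba}, which was exploited in \cite{AMMSS,GS} to obtain continuous symmetry breaking for spin systems in dimension at least three. It reduces \eqref{main} to a reconstruction result (Theorem \ref{thm:reconstruction}), whose proof is geometric. Bending a wrinkled surface creates Gaussian curvature proportional to the wrinkles. Thus, by comparing the Gaussian curvature with the wrinkles of a given size, one measures the curvature at much larger scales, and wrinkles of different sizes provide almost orthogonal measurements. Averaging them gives an error that decays logarithmically (Proposition \ref{prop:start}). To reach a power law we use the same measurements as one step of a Newton scheme (Proposition \ref{prop:newton}). The main difficulty is that the coefficients of the linearised problem are correlated with the errors left by the previous step; this is overcome in Lemma \ref{lem:key}.

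Our exponent is small, and we do not prove that it can be taken equal to one. The argument also needs the temperature to be that of polymerisation. In particular it does not apply to the flat metric $\gamma=0$, for which \eqref{anomalous} remains open.

The first section contains the reconstruction result, preceded by the necessary estimates on sums of local random variables and on the Gaussian curvature. In the second section we define the Gibbs measure, deduce \eqref{main}, and discuss the resulting order.

\subsection*{Notation}
Let $a_1,a_2,a_3\in\R^2$ be unit vectors with zero sum, $\cL:=\Z a_1\oplus\Z a_2$, and $\T_L:=\cL/L\cL$ for an integer $L\ge3$. The closed ball of $\T_L$ with centre $x$ and radius $r$ is $B(x,r)$, and $3B$ is the ball concentric with $B$ of triple radius. An \emph{edge field} is a map $\phi\colon\T_L\to\R^3$, where $\phi_i(x)$ is attached to the bond $\{x,x+a_i\}$; edge fields are multiplied componentwise. For functions, edge fields and finite sequences, $(\cdot,\cdot)$ and $|\cdot|$ are the scalar product and the norm of $\ell^2$, and $|\cdot|_p$ is the norm of $\ell^p$. For $t\ge1$, $\rho_t$ is the probability kernel on $\cL$ proportional to $(1-|x|/t)_+$. Thus $\rho_1$ is the Dirac mass, $\rho_t\le Ct^{-2}$, and $\Lip\rho_t\le Ct^{-3}$. The numbers $1,2,4,\dots$ are called \emph{dyadic}.

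For a random variable or field $F$ we write $\|F\|_p:=(\E|F|^p)^{1/p}$. We use the following facts on Gaussian Hilbert spaces, see \cite{Ja}: the conditional expectation given a subspace with orthogonal projection $P$ acts on the $n$-th chaos as $P^{\otimes n}$, and all $L^p$ norms, $p<\infty$, are equivalent on polynomials of bounded degree. Constants denoted by $C$ are absolute unless a dependence is indicated, and need not agree in different formulas.

\section{Reconstruction of a random surface from its metric}

For $\psi\colon\T_L\to\R$ we define the edge fields $d\psi$ and $b\psi$ by
\begin{align*}
d_i\psi(x)&:=\psi(x+a_i)-\psi(x)\,,\\
b_i\psi(x)&:=\psi(x)+\psi(x+a_i)-\psi(x-a_j)-\psi(x-a_k)\,,
\end{align*}
where $\{i,j,k\}=\{1,2,3\}$. To leading order in the slope, $\frac12(d\psi)^2$ is the elongation of the bonds on the graph of $\psi$, and $b\psi$ is proportional to the dihedral angles. Note that $b_i$ is the product of the backward differences along $a_j$ and $a_k$. Since $a_1+a_2+a_3=0$, every second difference is a combination of translates of $b_1,b_2,b_3$. The same is then true of every local linear expression that vanishes on affine functions. We denote by $\Pi$ the orthogonal projection onto $\ran b$; it commutes with translations.

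Let $\theta,\theta',\theta''$ be independent standard Gaussian vectors of $\ran b$, and let $g$ be the function with zero mean such that $bg=\theta$. Given $\mu\in(0,1]$ and $\nu\ge0$, we wish to recover $g$ from the \emph{data}
\begin{equation}\label{data}
\m:=\mu\theta+\sqrt{1-\mu^2}\,\theta'\,,\qquad \kk:=b^*\big(\tfrac12(dg)^2+\nu\theta''\big)\,,
\end{equation}
which are noisy versions of its dihedral angles and of its Gaussian curvature. If $F$ is a function of $\theta\in\ran b$, its gradient is denoted by $\nabla F$. For instance $\xi=(\phi,\theta)$ has $\nabla\xi=\Pi\phi$ and $\|\xi\|_2=|\nabla\xi|$.

Let $\cD_B$ be the $\sigma$-algebra generated by the values of $\m$ and $\kk$ in the ball $B$, and set
\[
\err_p(F;B):=\inf\big\{\|F-G\|_p\colon G\text{ is $\cD_B$-measurable}\big\}\,.
\]
The choice $G=\E[F\mid\cD_B]$ attains this infimum up to a factor $2$, for all $p$ at once.

\begin{definition}
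An $r$-probe centred at $x$ is a random variable $\xi=(\phi,\theta)$, where the edge field $\phi$ is supported in $B(x,r)$ and $\Lip\phi\le r^{-2}$. For dyadic $r$ we set
\[
e_p(r):=\sup\,\err_p\big(\xi;B(x,10r)\big)\,,
\]
the supremum being taken over all $L\ge L_0r$, all $x$, and all $r$-probes centred at $x$.
\end{definition}

The absolute constant $L_0$ is fixed below, and $L\ge L_0r$ is understood whenever we work at scale $r$. An $r$-probe satisfies $|\phi|_\infty\le C/r$, hence $\|\xi\|_2\le C$ and $e_2(r)\le e_4(r)\le C$.

\subsection{Locality}

We begin with two identities. The first is a discrete form of the static-geometric analogy of shell theory \cite{Ca}; the second expresses the invariance of the metric under infinitesimal rotations.

\begin{lemma}\label{lem:algebra}
The trilinear form $(b\chi,d\varphi\,d\psi)$ is symmetric in $\chi,\varphi,\psi$. Moreover
\begin{equation}\label{local}
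(b\chi,d\varphi\,d\psi)=\big(b\chi,Q(\varphi,b\psi)\big)\,,
\end{equation}
where $Q_i(\varphi,b\psi)(x)$ is a fixed linear combination of products $\varphi(y)\,b_l\psi(y')$, with $y$ and $y'$ at bounded distance from $x$.
\end{lemma}

\begin{proof}
On a triangle with vertices $x_1,x_2,x_3$, let $\chi^\circ$ be $\chi$ minus its mean over the vertices. The triangle contributes $-\frac32\chi^\circ(x_3)$ to the value of $b\chi$ on the side $\{x_1,x_2\}$, and on that side
\[
d\varphi\,d\psi=2\sum_l\varphi^\circ(x_l)\psi^\circ(x_l)-3\varphi^\circ(x_3)\psi^\circ(x_3)\,.
\]
Its contribution to the trilinear form is therefore $\frac92\sum_l\chi^\circ(x_l)\varphi^\circ(x_l)\psi^\circ(x_l)$, which is symmetric.

For a vector field $u$ set $D_iu:=a_i\cdot d_iu$. With $q_i:=q\cdot a_i$, the Fourier symbol of $b_i$ is
\begin{equation}\label{symbol}
\hat b_i(q)=(1-e^{-\im q_j})(1-e^{-\im q_k})\,.
\end{equation}
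Since $\overline{\hat b_i(q)}\,(e^{\im q_i}-1)$ does not depend on $i$ and $\sum_ia_i=0$, we have $Du\perp\ran b$. Define $v\colon\T_L\to\R^2$ by $a_i\cdot v=d_i\psi$ for $i=1,2$. The value of $d_i\varphi\,d_i\psi-D_i(\varphi v)$ at $x$ is
\[
\varphi(x+a_i)\big[d_i\psi(x)-a_i\cdot v(x+a_i)\big]-\varphi(x)\big[d_i\psi(x)-a_i\cdot v(x)\big]\,.
\]
Both brackets vanish for affine $\psi$, and \eqref{local} follows.
\end{proof}

Let $\cH$ be the Gaussian Hilbert space spanned by all values of $\theta,\theta',\theta''$, let $\cH_B$ be the subspace spanned by their values in $B$, and let $P_B$ be the orthogonal projection onto $\cH_B$. By Lemma \ref{lem:algebra},
\begin{equation}\label{gauss}
\big(b\chi,(d\psi)^2\big)=\big(b\psi,Q(\chi,b\psi)\big)\,.
\end{equation}
Taking for $\chi$ the Dirac mass at $y$, we see that $\kk(y)$ is measurable with respect to $\cH_{B(y,r_0)}$, where $r_0$ is a sufficiently large absolute constant. We fix $L_0:=100+10r_0$ and abbreviate
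\[
\cH_{z,s}:=\cH_{B(z,10s+r_0)}\,,\qquad P_{z,s}:=P_{B(z,10s+r_0)}\,.
\]
Thus $s$-probes centred at $z$ and $\cD_{B(z,10s)}$-measurable variables are measurable with respect to $\cH_{z,s}$. These spaces are not independent, even for distant centres. The next lemma is a substitute for independence.

\begin{lemma}\label{lem:locality}
The following hold.
\begin{itemize}
\item[(i)] Let $B$ be a ball with radius between $r_0$ and $L/10$. Every $\xi=(\phi,\theta)$ with $\phi$ supported in $B$ can be written as $(\phi_\xi,\theta)$, where $\phi_\xi$ depends linearly on $\xi$, is supported in $3B$, and satisfies $|\phi_\xi|\le C\|\xi\|_2$.
\item[(ii)] If $s\ge1$ and $z$ ranges over an $s/4$-separated set, then $\sum_zP_{z,s}\le C$.
\item[(iii)] If $\xi$ is an $r$-probe and $1\le s\le r$, then $\|P_{z,s}\xi\|_2\le C(s/r)^{1/2}$ for every $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\psi$, subtract an affine function and multiply by a smooth cut-off. By the discrete Poincar\'e inequality, applied twice, we obtain $\psi'$ with $b\psi'=b\psi$ in $B$ and $|b\psi'|\le C|1_{3B}\,b\psi|$. Hence
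\[
|(\phi,b\psi)|=|(\Pi\phi,b\psi')|\le C\|\xi\|_2\,|1_{3B}\,b\psi|\,,
\]
and (i) follows from the Riesz theorem in the space of all fields $1_{3B}\,b\psi$. By duality, every linear function $\xi$ of $\theta$ satisfies
\begin{equation}\label{projection}
\|P_B\xi\|_2\le C\,|1_{3B}\nabla\xi|\,.
\end{equation}
The same holds for $\theta'$ and $\theta''$. This gives (ii), since the tripled balls have bounded overlap.

For an $r$-probe $(\phi,\theta)$ and $1\le t\le r$ we have $|\phi-\rho_t*\phi|\le Ct/r$ and $|\rho_t*\Pi\phi|_\infty\le C/t$. Therefore \eqref{projection} yields $\|P_{z,s}\xi\|_2\le C(t/r+s/t)$, and we choose $t=\sqrt{rs}$.
\end{proof}

\subsection{Sums of local random variables}

We shall need the following Gaussian H\"older inequality, which is a form of the geometric Brascamp--Lieb inequality.

\begin{theorem}\label{thm:holder}\cite[Theorem 1]{CDP}
Let $\cH_z$ be finitely many subspaces of $\cH$ whose orthogonal projections satisfy $\sum_zP_z\le A$, with $A\ge1$. If $G_z\ge0$ is measurable with respect to $\cH_z$, then $\E\prod_zG_z\le\prod_z\|G_z\|_A$.
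\end{theorem}

\begin{lemma}\label{lem:sums}
Let $\cH_z$ and $A$ be as in Theorem \ref{thm:holder}, and let $F=\sum_zF_z$.
\begin{itemize}
\item[(i)] If each $F_z$ is centred and measurable with respect to $\cH_z$, then for $2\le p\le4$
\[
\|F\|_p\le C(A)\Big[\Big(\sum_z\|F_z\|_2^2\Big)^{1/2}+\Big(\sum_z\|F_z\|_p^p\Big)^{1/p}\Big]\,.
\]
\end{itemize}
Let now $U\subset\cH$ be a subspace whose projection satisfies $\|P_zP_U\|\le\tau\le\frac12$ for all $z$.
\begin{itemize}
\item[(ii)] If each $F_z$ is measurable with respect to $\cH_z+U$, then
\[
\|F-\E[F\mid U]\|_2^2\le2A\sum_z\|F_z\|_2^2\,.
\]
\item[(iii)] If each $F_z$ is measurable with respect to $\cH_z$, centred, and orthogonal to $\cH$, then
\[
\|\E[F\mid U]\|_2^2\le A\tau^2\sum_z\|F_z\|_2^2\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
A family of orthogonal projections has sum at most $A$ if and only if $\|\sum v_z\|^2\le A\sum\|v_z\|^2$ for all $v_z$ in the respective ranges. Since $\sum_zP_z^{\otimes n}\le A$ for every $n\ge1$, under the assumptions of (i) we have
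\begin{equation}\label{bessel}
\|F\|_2^2\le Av^2\,,\qquad v^2:=\sum_z\|F_z\|_2^2\,.
\end{equation}
For the higher moments we use the truncation of Fuk and Nagaev \cite{FN}. Let $y>v>0$, $F_z':=\min\{F_z,y/(3A)\}$, and $\beta:=3y^{-1}\log(y^2/v^2)$. The function $(e^t-1-t)/t^2$ is increasing and $\E F_z'\le0$, so that
\[
\E e^{A\beta F_z'}\le\exp\big(9A^2\|F_z\|_2^2/v^2\big)\,.
\]
By Theorem \ref{thm:holder}, $\E\exp(\beta\sum F_z')\le e^{9A}$. Arguing in the same way for $-F$, we get
\[
\PP(|F|>y)\le2e^{9A}(v/y)^6+\sum_z\PP\big(|F_z|>y/(3A)\big)\,,
\]
and (i) follows by integration in $y$.

For $v_z\in\cH_z$ we have
\[
\Big\|\sum_z(1-P_U)v_z\Big\|_2^2\le A\sum_z\|v_z\|_2^2\le2A\sum_z\|(1-P_U)v_z\|_2^2\,.
\]
Hence the spaces $(1-P_U)\cH_z$, which are independent of $U$, satisfy our assumption with constant $2A$. Applying \eqref{bessel} conditionally on $U$ gives (ii).

Finally, if $G$ belongs to the $n$-th chaos of $U$, then $\sum_z\|P_z^{\otimes n}G\|_2^2\le A\tau^{2(n-1)}\|G\|_2^2$. As only $n\ge2$ occurs in (iii), that claim follows by duality.
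\end{proof}

For every dyadic $s$ we fix a maximal $s/4$-separated set $\cZ_s\subset\T_L$ and a partition of unity $\{\zeta_z\}_{z\in\cZ_s}$, with $\zeta_z\ge0$ supported in $B(z,s)$ and $\Lip\zeta_z\le C/s$. For any edge field $\phi$, the identity $\phi=\sum\zeta_z\phi$ gives
\begin{equation}\label{split}
(\phi,\theta)=\sum_z\lambda_z\xi_z\,,\qquad|\lambda|_\infty\le C\big(s|\phi|_\infty+s^2\Lip\phi\big)\,,
\end{equation}
where $\xi_z$ is an $s$-probe centred at $z$ and the sum runs over the points within distance $s$ of the support of $\phi$. For any coefficients $\lambda_z$ and any such probes, Lemmas \ref{lem:locality}(ii) and \ref{lem:sums}(i) yield
\begin{equation}\label{sum}
\Big\|\sum_z\lambda_z\big(\xi_z-\E[\xi_z\mid\cD_{B(z,10s)}]\big)\Big\|_4\le C\big(|\lambda|\,e_2(s)+|\lambda|_4\,e_4(s)\big)\le C|\lambda|\,e_4(s)\,.
\end{equation}
An $r$-probe with $r\ge2s$ splits into at most $C(r/s)^2$ terms with $|\lambda|_\infty\le Cs/r$, and $r+11s\le10r$. Consequently
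\begin{equation}\label{improve}
e_4(r)\le Ce_2(s)+C(s/r)^{1/2}e_4(s)\le Ce_4(s)\quad\text{for all dyadic }r\ge s\,.
\end{equation}

\subsection{Measuring curvature by means of wrinkles}

Fix three smooth functions $\chi^1,\chi^2,\chi^3$ supported in the unit disc such that the matrix
\begin{equation}\label{profiles}
\Big(\int(a_i\cdot\nabla\chi^l)^2\,\mathrm dx\Big)_{i,l}
\end{equation}
is invertible. This is possible because, after a linear change of variables and a multiplication by a constant, $\int\nabla\chi\otimes\nabla\chi$ can be any positive definite matrix. A \emph{wrinkle} of size $t$ at $y$ is one of the lattice functions $\chi^l_{t,y}:=t\,\chi^l((\cdot-y)/t)$, with $t$ dyadic. Its differences of order $n\le4$ are bounded by $Ct^{1-n}$.

Given a wrinkle $\chi$ and a dyadic $J\le t$, we set $g_J:=\rho_J*g$ and
\[
K:=\tfrac12\big(b\chi,(dg)^2\big)\,,\qquad K^J:=\tfrac12\big(b\chi,(dg_J)^2\big)\,.
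\]
These are quadratic forms in $\theta$. They are centred, because constant edge fields are orthogonal to $\ran b$. The first one is observed up to a noise of bounded variance:
\begin{equation}\label{observed}
(\chi,\kk)=K+\nu\,(b\chi,\theta'')\,,\qquad|b\chi|\le C\,.
\end{equation}
From now on, sums over $j$ run over dyadic values.

\begin{lemma}\label{lem:curvature}
There is an absolute dyadic constant $r_1$ such that the following hold for every wrinkle of size $t$ at $y$, provided $L\ge L_0r_1t$.
\begin{itemize}
\item[(i)] $K^J$ is a linear combination of products of two $J$-probes centred in $B(y,Ct)$, whose coefficients have $\ell^1$ norm at most $Ct^3J^{-2}$.
\item[(ii)] $\|K-K^J\|_2\le CJ$ and $\|K\|_2\le Ct$.
\item[(iii)] $\err_3\big(K^J;B(y,Ct)\big)\le C\nu+C\sum_{j\le r_1J}j\,e_4(j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each value of $bg_J=\rho_J*\theta$ is a $J$-probe multiplied by $C/J$. Since $|\chi|_1\le Ct^3$, (i) follows from \eqref{gauss}.

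By \eqref{local} and a telescopic sum,
\begin{equation}\label{telescope}
K-K^J=\frac12\sum_{j<J}\big(b\chi,\,Q(g_j-g_{2j},\,bg_j+bg_{2j})\big)\,.
\end{equation}
As $\rho_j$ is even, the discrete Taylor formula shows that $g-g_j$ is the convolution of $\theta$ with a kernel supported in $B(0,Cj)$ and of $\ell^1$ norm at most $Cj^2$. From
\[
g_j-g_{2j}=\rho_j*(g-g_{2j})-\rho_{2j}*(g-g_j)
\]
we deduce that $g_j-g_{2j}$ is the convolution of $\theta$ with a $C/j$-Lipschitz kernel supported in $B(0,Cj)$. Hence, for a suitable $r_1$, the $j$-th term of \eqref{telescope} has the form $\sum_{z\in\T_L}F_z$, where $F_z$ is a sum of boundedly many products of two $r_1j$-probes centred at $z$, with coefficients at most $C|b\chi(z)|$. Replacing both factors by their conditional expectations and using H\"older's inequality, we find
\[
\big\|F_z-\E[F_z\mid\cD_{B(z,10r_1j)}]\big\|_3\le C|b\chi(z)|\,e_4(r_1j)\,.
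\]
Divide $\T_L$ into at most $Cj^2$ sets that are $r_1j/4$-separated, and apply Lemma \ref{lem:sums}(i) to each of them. By the Cauchy--Schwarz inequality,
\[
\err_3\Big(\sum_zF_z;B(y,Ct)\Big)\le Cj\,|b\chi|\,e_4(r_1j)\le Cj\,e_4(r_1j)\,.
\]
Together with \eqref{observed}, this proves (iii). The same argument with expectations in place of conditional expectations gives $\|K-K^J\|_2\le CJ$. The bound on $\|K\|_2$ follows from this and from (i), with $J=t$.
\end{proof}

We now write an edge field as a combination of squared gradients of wrinkles, much as a metric is decomposed in Nash's construction \cite{Na}, and average over $N$ sizes. The choice of $K_\alpha$ and $\xi_\alpha$ below is meant to make \eqref{inverse} an approximate inversion of the linearised Gaussian curvature.

\begin{lemma}\label{lem:wrinkles}
There are absolute constants $N_0,t_0$ with the following property. Let $N\ge N_0$ be an integer, let $r\ge t_04^N$ be dyadic, and let $\xi$ be an $r$-probe centred at $x$. Then there are finitely many wrinkles $\chi_\alpha$, located in $B(x,r)$ and of sizes between $4^{-N}r$ and $2^{-N}r$, and numbers $c_\alpha$ with
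\begin{equation}\label{coeff}
\sum_\alpha|c_\alpha|\le C16^N/r\,,
\end{equation}
such that, with $K_\alpha:=\frac12(b\chi_\alpha,(dg)^2)$ and $\xi_\alpha:=(b\chi_\alpha,\theta)$,
\begin{align}
\Big\|\xi-\frac1\mu\sum_\alpha c_\alpha(b\chi_\alpha,\m)K_\alpha\Big\|_2&\le\frac C{\mu\sqrt N}\,,\label{measure}\\
\Big\|\nabla\xi-\sum_\alpha c_\alpha\xi_\alpha\nabla K_\alpha\Big\|_2&\le\frac C{\sqrt N}\,.\label{inverse}
\end{align}
\end{lemma}

\begin{proof}
We choose $N_0$ so large that, for $t\le2^{-N}r$ and $y\in B(x,r)$, we have $r_1t\le r$, and the balls and the supports of the probes in Lemma \ref{lem:curvature} lie in $B(x,2r)$. The matrix $M_t$ with entries $t^{-2}|d_i\chi^l_{t,0}|^2$ converges, as $t\to\infty$, to a positive multiple of \eqref{profiles}. Thus $M_t^{-1}$ is bounded for $t\ge t_0$.

Let $\xi=(\phi,\theta)$. We let $t$ range over the $N$ dyadic numbers in $[4^{-N}r,2^{-N}r)$ and set, for $\alpha=(t,y,l)$,
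\[
\chi_\alpha:=\chi^l_{t,y}\,,\qquad c_\alpha:=\frac1{Nt^2}\big(M_t^{-1}\phi(y)\big)_l\,.
\]
Then $|c_\alpha|\le C/(Nt^2r)$, which gives \eqref{coeff}. For fixed $t$, the field $N\sum_{y,l}c_\alpha(d\chi_\alpha)^2$ is supported in $B(x,2r)$ and, by the definition of $M_t$, differs from $\phi$ by at most $Ct/r^2$ at each point. Therefore
\begin{equation}\label{mean}
\Big|\phi-\sum_\alpha c_\alpha(d\chi_\alpha)^2\Big|\le C2^{-N}\,.
\end{equation}
Next let $\psi_t:=\sum_{y,l}c_\alpha K_\alpha\chi_\alpha$. At each point $z$ at most $Ct^2$ terms contribute, so Lemma \ref{lem:curvature}(ii) gives
\[
\|\psi_t(z)\|_2\le\frac{Ct^2}{Nr}\,,\qquad\|b^*b\psi_t(z)\|_2\le\frac C{Nrt^2}\,.
\]
It follows that $|\E(b\psi_t,b\psi_{t'})|\le CN^{-2}(t/t')^2$ for $t\le t'$. Summing over $t$ and $t'$,
\begin{equation}\label{tensor}
\Big\|\sum_\alpha c_\alpha K_\alpha\,b\chi_\alpha\Big\|_2^2\le\frac CN\,.
\end{equation}

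Write $K_\alpha=\frac12(\theta,S_\alpha\theta)$, where $S_\alpha$ is a symmetric traceless operator on $\ran b$. Then $\nabla K_\alpha=S_\alpha\theta$, and the symmetry in Lemma \ref{lem:algebra} gives $S_\alpha b\chi_\alpha=\Pi(d\chi_\alpha)^2$. Hence the first chaos component of $\mu^{-1}(b\chi_\alpha,\m)K_\alpha$ is $((d\chi_\alpha)^2,\theta)$, and the expectation of $\xi_\alpha\nabla K_\alpha$ is $\Pi(d\chi_\alpha)^2$. The corresponding parts of \eqref{measure} and \eqref{inverse} are bounded by \eqref{mean}.

The remaining parts are Wick polynomials, of degree three and two respectively. Their norms are at most $C/\mu$, respectively $C$, times the Hilbert--Schmidt norm of $\sum_\alpha c_\alpha\,b\chi_\alpha\otimes S_\alpha$. Since $\E K_\alpha K_{\alpha'}=\frac12\operatorname{tr}(S_\alpha S_{\alpha'})$, the square of this norm is twice the left-hand side of \eqref{tensor}.
\end{proof}

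\begin{proposition}\label{prop:start}
For every $\Theta\ge1$ we have $e_4(r)\to0$ as $r\to\infty$, uniformly for $\mu^{-1},\nu\le\Theta$.
\end{proposition}

\begin{proof}
The variable $\mu^{-1}\sum c_\alpha(b\chi_\alpha,\m)(\chi_\alpha,\kk)$ is $\cD_{B(x,10r)}$-measurable. By \eqref{observed}, \eqref{coeff} and \eqref{measure},
\[
e_2(r)\le C\mu^{-1}\big(N^{-1/2}+\nu16^N/r\big)\quad\text{for }r\ge t_04^N\,.
\]
Thus $e_2(r)\to0$, and we conclude by \eqref{improve}.
\end{proof}

\subsection{Reconstruction result}

The next lemma says that, up to a correction which can be computed from the data, the errors made at a small scale behave as if they were independent of the modes of a much larger scale. It is essential that the constant multiplying $\|R\|_2$ does not depend on $M$.

\begin{lemma}\label{lem:key}
Let $M\ge1$ and $\delta\in(0,1)$. For every sufficiently large dyadic $\Lambda$, depending only on $M$ and $\delta$, there is $C_*=C_*(M,\delta,\Lambda)$ with the following property. Let $s$ be dyadic, $r:=\Lambda s$, $e:=e_4(s)$, $B:=B(x,10r)$, and let $\mathcal P$ be the set of $2r$-probes centred at $x$. With each $\xi\in\mathcal P$ one can associate a $\cD_B$-measurable variable $\tilde\xi$ so that
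\begin{equation}\label{tilde}
\|\xi-\tilde\xi\|_4\le Ce\,,\qquad\|\tilde\xi\|_{20}\le C_*\,,
\end{equation}
and
\begin{equation}\label{key}
\err_2\Big(\sum_nk_np_n(\xi_n-\tilde\xi_n);B\Big)\le C\big(\|R\|_2+\delta\big)e+C_*e^2\,,\qquad R:=\sum_nk_np_n\nabla\xi_n\,,
\end{equation}
for all finite sums in which $\sum|k_n|\le M$, $\xi_n\in\mathcal P$, and each $p_n$ is either $1$ or a product of two elements of $\mathcal P$.
\end{lemma}

\begin{proof}
({\it Construction of $\tilde\xi$})
Let $z$ range over $\cZ_s\cap B(x,8r)$, so that $B(z,10s)\subset B$. For a small absolute $c_0>0$, the variables $\xi_{z,i}:=c_0s^{-1}(\zeta_z,\theta_i)$ are $s$-probes. We set
\[
\varepsilon_{z,i}:=\xi_{z,i}-\E[\xi_{z,i}\mid\cD_{B(z,10s)}]\,,
\]
so that $\|\varepsilon_{z,i}\|_4\le2e$. Let $t:=\Lambda^{2/3}s$. For $\xi$ in the linear span of $\mathcal P$, take $\phi_\xi$ from Lemma \ref{lem:locality}(i), applied to $B(x,2r)$, and define
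\[
f_\xi:=\rho_t*\phi_\xi\,,\qquad\lambda_{z,i}(\xi):=c_0^{-1}s\,(f_\xi)_i(z)\,,\qquad Z(\xi):=\sum_{z,i}\lambda_{z,i}(\xi)\,\varepsilon_{z,i}\,.
\]
All of these are linear in $\xi$, and $f_\xi$ is supported in $B(x,7r)$. Since $\sum_z\rho_t(z-y)\le Cs^{-2}$ for every $y$, Jensen's inequality and \eqref{sum} give
\begin{equation}\label{linear}
|\lambda(\xi)|\le C|\phi_\xi|\le C|\nabla\xi|\,,\qquad\|Z(\xi)\|_4\le C|\nabla\xi|\,e\,.
\end{equation}
Let $\xi=(\phi,\theta)\in\mathcal P$. As $\Pi\phi=\Pi\phi_\xi$, we have $(\rho_t*\phi,\theta)=(f_\xi,\theta)$, and therefore
\begin{equation}\label{three}
\xi=\sum_{z,i}\lambda_{z,i}(\xi)\,\xi_{z,i}+(\phi-\rho_t*\phi,\theta)+\sum_z\big(\zeta_z(f_\xi-f_\xi(z)),\theta\big)\,.
\end{equation}
The last two terms are combinations of at most $C\Lambda^2$ probes of scale $s$. Their coefficients are bounded by $Cst/r^2$, by \eqref{split}, and by $Cs^2\Lip f_\xi\le Cs^2/t^2$, respectively. In both cases the $\ell^2$ norm of the coefficients is at most $C\Lambda^{-1/3}$. We define $\tilde\xi$ by replacing each $s$-probe in \eqref{three} by its conditional expectation given $\cD_{B(z,10s)}$, where $z$ is its centre. By \eqref{sum},
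\begin{equation}\label{approx}
\|\xi-\tilde\xi-Z(\xi)\|_4\le C\Lambda^{-1/3}e\,.
\end{equation}
This and the triangle inequality give \eqref{tilde}.

\medskip
({\it A finite family of modes})
By the compactness of bounded sets of Lipschitz functions, $\mathcal P$ is covered by a number of $L^2$ balls of radius $\delta/(2M)$ that depends only on $\delta/M$. Choose elements of $\mathcal P$ one after the other, each at distance larger than $\delta/M$ from the span of the previous ones, for as long as possible. The process stops after at most $C(M,\delta)$ steps. Let $U$ be the span of the chosen probes. Every element of $\mathcal P$ is within $\delta/M$ of $U$. Moreover, by the Gram--Schmidt procedure, every unit vector of $U$ is a combination of the chosen probes with coefficients bounded by $C(M,\delta)$. By Lemma \ref{lem:locality}(iii),
\[
\tau:=\max_z\|P_{z,s}P_U\|\le C(M,\delta)\Lambda^{-1/2}\,.
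\]
We take $\Lambda$ so large that $\tau\le\frac12$ and $M(\tau^{1/3}+\Lambda^{-1/3})\le\delta$.

Let $\bar p_n$ be obtained from $p_n$ by projecting its factors on $U$, and set
\[
\Psi:=\sum_nk_n\bar p_nZ(\xi_n)=\sum_{z,i}\ell_{z,i}\,\varepsilon_{z,i}\,,\qquad\ell:=\sum_nk_n\bar p_n\lambda(\xi_n)\,.
\]
Since $\|p_n-\bar p_n\|_4\le C\delta/M$, it follows from \eqref{linear} and \eqref{approx} that $\Psi$ differs from the sum in \eqref{key} by at most $C\delta e$ in $L^2$. Furthermore, \eqref{linear} and the linearity of $\lambda$ give $|\ell|\le C|\sum k_n\bar p_n\nabla\xi_n|$ for every realisation, whence
\[
\|\ell\|_2\le C(\|R\|_2+\delta)\,.
\]

\medskip
({\it Conditional fluctuations})
Each $\ell_{z,i}$ is a polynomial of degree at most two in the variables of $U$. By Lemma \ref{lem:sums}(ii), H\"older's inequality, and the equivalence of norms on such polynomials,
\[
\|\Psi-\E[\Psi\mid U]\|_2^2\le C\sum_{z,i}\|\ell_{z,i}\|_4^2\,\|\varepsilon_{z,i}\|_4^2\le C\|\ell\|_2^2\,e^2\le C(\|R\|_2+\delta)^2e^2\,.
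\]

\medskip
({\it Conditional mean})
It remains to estimate
\[
\E[\Psi\mid U]=\sum_nk_n\bar p_n\,\E[Z(\xi_n)\mid U]
\]
from the data. Let $v_n\in U$ be the first chaos component of $\E[Z(\xi_n)\mid U]$; then $\|v_n\|_2\le Ce$. The difference $\E[Z(\xi_n)\mid U]-v_n$ has norm at most $C\tau e$ in $L^2$, by Lemma \ref{lem:sums}(iii), and at most $Ce$ in $L^4$. By interpolation its norm in $L^3$ is at most $C\tau^{1/3}e$. Hence
\[
\Big\|\E[\Psi\mid U]-\sum_nk_n\bar p_nv_n\Big\|_2\le CM\tau^{1/3}e\le C\delta e\,.
\]
Now $\sum k_n\bar p_nv_n$ is a combination of products of at most three elements of $\mathcal P$, with coefficients of $\ell^1$ norm at most $C(M,\delta)e$. Each of these products has $\err_2(\,\cdot\,;B)\le Ce$, as one sees from \eqref{tilde} upon replacing the factors by their conditional expectations given $\cD_B$. Thus $\err_2(\sum k_n\bar p_nv_n;B)\le C_*e^2$, and \eqref{key} is proven.
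\end{proof}

The noise and the errors at all scales up to $s$ enter the next step through the quantity
\[
\cE(s):=\frac1s\Big(\nu+\sum_{j\le s}j\,e_4(j)\Big)\ge e_4(s)\,.
\]

\begin{proposition}[Newton step]\label{prop:newton}
Let $\delta\in(0,1)$. For every sufficiently large dyadic $\Lambda$, depending only on $\delta$, and every dyadic $s$,
\[
e_2(\Lambda s)\le C\delta\,\cE(s)+C(\delta,\Lambda)\,\cE(s)^{3/2}\,.
\]
\end{proposition}

\begin{proof}
Let $r:=\Lambda s$, $e:=e_4(s)$, let $\xi$ be an $r$-probe centred at $x$, and let $B:=B(x,10r)$. Fix the least integer $N\ge\max\{N_0,\delta^{-2}\}$, and let $J$ be the largest dyadic number not exceeding $\delta16^{-N}r$. For large $\Lambda$ we have $J\ge s$ and $r\ge t_04^N$, so Lemma \ref{lem:wrinkles} applies, and \eqref{coeff} gives
\begin{equation}\label{small}
J\sum_\alpha|c_\alpha|\le C\delta\,.
\end{equation}
Let $\hat K_\alpha$ and $\hat\xi_\alpha$ be the conditional expectations of $K_\alpha^J$ and $\xi_\alpha$ given $\cD_B$. By Lemma \ref{lem:curvature}(iii) and \eqref{improve}, $\|K^J_\alpha-\hat K_\alpha\|_3\le CJ\cE(s)$. Since $\|\hat\xi_\alpha\|_6\le C$, we get
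\begin{equation}\label{remainder}
\Big\|\sum_\alpha c_\alpha\hat\xi_\alpha(K_\alpha^J-\hat K_\alpha)\Big\|_2\le C\delta\,\cE(s)\,.
\end{equation}

Let $\mathcal P$ be as in Lemma \ref{lem:key}. The variable $\xi/4$ belongs to $\mathcal P$. Each $\xi_\alpha$, and each $J$-probe in Lemma \ref{lem:curvature}(i), is an element of $\mathcal P$ multiplied by at most $C(\delta)$. We may therefore write
\[
K_\alpha^J=\sum_\beta k_{\alpha\beta}\,\xi'_\beta\xi''_\beta\,,\qquad\xi'_\beta,\xi''_\beta\in\mathcal P\,,\qquad\sum_{\alpha,\beta}|c_\alpha k_{\alpha\beta}|\le C(\delta)\,.
\]
We apply Lemma \ref{lem:key} with a sufficiently large $M=M(\delta)$, denote by $\tilde\xi$ four times the variable associated with $\xi/4$, and define the $\cD_B$-measurable variable
\[
G:=\tilde\xi+\sum_\alpha c_\alpha\hat\xi_\alpha\Big(\hat K_\alpha-\sum_\beta k_{\alpha\beta}\,\tilde\xi'_\beta\tilde\xi''_\beta\Big)\,.
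\]
Set $Z'_\beta:=\xi'_\beta-\tilde\xi'_\beta$ and $Z''_\beta:=\xi''_\beta-\tilde\xi''_\beta$. Then $\xi-G$ is the sum of the term in \eqref{remainder} and of
\begin{align*}
\Psi_1&:=\xi-\tilde\xi-\sum_{\alpha,\beta}c_\alpha k_{\alpha\beta}\,\xi_\alpha\big(\xi'_\beta Z''_\beta+\xi''_\beta Z'_\beta\big)\,,\\
\Psi_2&:=\sum_{\alpha,\beta}c_\alpha k_{\alpha\beta}\Big[(\xi_\alpha-\hat\xi_\alpha)\big(\xi'_\beta Z''_\beta+\xi''_\beta Z'_\beta\big)+\hat\xi_\alpha Z'_\beta Z''_\beta\Big]\,.
\end{align*}
By \eqref{tilde} and interpolation between $L^4$ and $L^{20}$, the variables $Z'_\beta$, $Z''_\beta$ and $\xi_\alpha-\hat\xi_\alpha$ have norm at most $C(\delta,\Lambda)e^{3/4}$ in $L^5$. Each term of $\Psi_2$ contains two of them and a third factor bounded in $L^{10}$. Hence $\|\Psi_2\|_2\le C(\delta,\Lambda)e^{3/2}$.

The variable $\Psi_1$ has the form considered in \eqref{key}, with
\[
R=\nabla\xi-\sum_\alpha c_\alpha\xi_\alpha\nabla K_\alpha^J\,.
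\]
As $K_\alpha-K_\alpha^J$ is a centred quadratic form, Lemma \ref{lem:curvature}(ii) gives
\[
\|\xi_\alpha\nabla(K_\alpha-K^J_\alpha)\|_2\le C\|K_\alpha-K_\alpha^J\|_2\le CJ\,.
\]
By \eqref{inverse} and \eqref{small} we obtain $\|R\|_2\le C\delta$. Therefore $\err_2(\Psi_1;B)\le C\delta e+C(\delta,\Lambda)e^2$, and the claim follows because $e\le\min\{C,\cE(s)\}$.
\end{proof}

\begin{theorem}[Reconstruction]\label{thm:reconstruction}
There is an absolute constant $\eta\in(0,1)$ such that, if $\mu^{-1},\nu\le\Theta$, then
\[
e_4(r)\le C(\Theta)\,r^{-\eta/2}\quad\text{for every dyadic }r\,.
\]
\end{theorem}

\begin{proof}
Let $\delta$ and $\Lambda$ be as in Proposition \ref{prop:newton}. By \eqref{improve} we have $e_4(j)\le C\cE(s)$ for $j\ge s$, while for $j\ge\Lambda^2s$
\[
e_4(j)\le Ce_2(\Lambda s)+C\Lambda^{-1/2}e_4(\Lambda s)\le C(\delta+\Lambda^{-1/2})\cE(s)+C(\delta,\Lambda)\cE(s)^{3/2}\,.
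\]
In the definition of $\cE(\Lambda^3s)$, the term $\nu$ and the terms with $j<\Lambda^2s$ contribute at most $C\Lambda^{-1}\cE(s)$. Consequently
\[
\cE(\Lambda^3s)\le C(\delta+\Lambda^{-1/2})\cE(s)+C(\delta,\Lambda)\cE(s)^{3/2}\,.
\]
We fix first $\delta$ and then $\Lambda\ge2$ so that the first coefficient is at most $\frac14$. These choices are absolute. Hence there is an absolute $\epsilon_0>0$ such that $\cE(s)\le\epsilon_0$ implies $\cE(\Lambda^3s)\le\frac12\cE(s)$.

By Proposition \ref{prop:start} there is a dyadic $s_0$, depending only on $\Theta$, with $\cE(s_0)\le\epsilon_0$. Then $\cE(\Lambda^{3n}s_0)\le2^{-n}\epsilon_0$ for all $n$, and \eqref{improve} gives $e_4(r)\le C2^{-n}$ for $r\ge\Lambda^{3n}s_0$. This is the assertion, with $\eta$ defined by $\Lambda^{3\eta}=4$.
\end{proof}

\begin{remark}
The observation $\m$ is needed only to start the scheme. In the Newton step the amplitudes of the wrinkles are taken from the previous approximation, which is why $\eta$ is independent of $\mu$.
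\end{remark}

\section{Application to polymerised membranes}

We now turn to the discrete version of \eqref{fvk}. Let $\cC$ be the space of in-plane strains $Du$, where $u\colon\cL\to\R^2$ is the sum of an $L\cL$-periodic map and of a linear map. The linear part is left free, which means that no tension is applied. For $Du\in\cC$ and $w\colon\T_L\to\R$ with zero mean, the energy is
\begin{equation}\label{energy}
H(u,w):=\frac Y2\Big|Du+\frac12(dw)^2-\gamma\Big|^2+\frac\kappa2\,|bw-\omega|^2\,.
\end{equation}
Each of its terms involves at most two adjacent triangles. None of them changes under the linearised rotation
\[
w\mapsto w+p\cdot x\,,\qquad u\mapsto u-wp-\tfrac12(p\cdot x)p\,,\qquad p\in\R^2\,,
\]
so the local interactions do not select a slope.

Let $\kappa,Y,T,\Delta>0$. The edge fields $\omega$ and $\gamma$ are random and are generated as follows.
\begin{itemize}
\item[(a)] The values of $\omega$ are independent centred Gaussians of variance $\Delta$.
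\item[(b)] Given $\omega$, a function $h$ with zero mean is sampled from the density proportional to $\exp\big(-\frac\kappa{2T}|bh-\omega|^2\big)$.
\item[(c)] We set $\gamma:=\frac12(dh)^2+\sqrt{T/Y}\,W$, where $W$ is a standard Gaussian edge field independent of $(\omega,h)$.
\end{itemize}
Given $\omega$ and $\gamma$, the Gibbs measure has density proportional to $e^{-H/T}$ with respect to the Lebesgue measure in $(Du,w)$. We write $\langle\cdot\rangle$ and $\Var$ for the corresponding mean and variance, and $\E$ for the average over (a)--(c).

For a nonzero wave vector $q$ of $\T_L$, taken in the first Brillouin zone, let $\hat w(q):=L^{-1}\sum_xe^{-\im q\cdot x}w(x)$. The effective bending rigidity is defined by
\begin{equation}\label{def-kappa}
\E\Var\hat w(q)=\frac T{\kappa_R(q)\,|\hat b(q)|^2}\,.
\end{equation}
By \eqref{symbol}, $|\hat b(q)|$ is comparable to $|q|^2$. The left-hand side of \eqref{def-kappa}, divided by $T$, is the mean linear response of the height to a transverse force with wave vector $q$.

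\subsection{The Gibbs measure as a conditional law}

We set
\begin{equation}\label{parameters}
\sigma^2:=\Delta+\frac T\kappa\,,\qquad\mu:=\frac{\sqrt\Delta}\sigma\,,\qquad\nu:=\frac1{\sigma^2}\sqrt{\frac TY}\,,
\end{equation}
and denote by $\cD$ the $\sigma$-algebra generated by $\Pi\omega$ and $\Pi\gamma$.

\begin{lemma}\label{lem:nishimori}
The law of $w$ under the Gibbs measure is the conditional law of $h$ given $\cD$. Moreover,
\[
g:=h/\sigma\,,\qquad\m:=\Pi\omega/\sqrt\Delta\,,\qquad\kk:=b^*\gamma/\sigma^2
\]
are distributed as in \eqref{data}, and $\m,\kk$ generate $\cD$.
\end{lemma}

\begin{proof}
We first check that $\cC=(\ran b)^\perp$. Orthogonality for periodic $u$ was shown in the proof of Lemma \ref{lem:algebra}. For $q\ne0$ at least two of the numbers $e^{\im q_i}$ differ from $1$, so the symbol of $D$ has rank two and $\hat b(q)\ne0$. At $q=0$ the symbol of $b$ vanishes, and the linear maps $u$ produce all constant edge fields.

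The integration over $Du$ is therefore Gaussian and leaves for $w$ a density proportional to
\[
\exp\Big(-\frac\kappa{2T}|bw-\Pi\omega|^2\Big)\,\exp\Big(-\frac Y{2T}\Big|\frac12\Pi(dw)^2-\Pi\gamma\Big|^2\Big)\,.
\]
Up to constants, the first factor is the density of $h$ given $\Pi\omega$, and the second is the density of $\Pi\gamma$ given $\Pi\omega$ and $h=w$. The first claim is then Bayes' formula.

For the second, observe that $bh-\Pi\omega$ is independent of $\omega$ and is $\sqrt{T/\kappa}$ times a standard Gaussian vector of $\ran b$. Thus $\theta=bg$ and $\m$ are jointly Gaussian standard vectors with correlation $\mu$. We take $\theta'':=\Pi W$ and note that $b^*\gamma$ and $\Pi\gamma$ determine each other.
\end{proof}

\subsection{Bending rigidity and orientational order}

\begin{theorem}[Anomalous bending rigidity]\label{thm:rigidity}
Let $\eta$ be the absolute constant of Theorem \ref{thm:reconstruction}. For all $\kappa,Y,\Delta,T_0>0$ there is $c>0$ such that
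\[
\kappa_R(q)\ge\max\big\{\kappa,\;c\,T\,|q|^{-\eta}\big\}
\]
for every $T\in(0,T_0]$, every $L$, and every nonzero wave vector $q$ of $\T_L$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:nishimori}, $\E\Var\hat w(q)$ is the least mean square error in the approximation of $\hat h(q)$ by $\cD$-measurable variables. Equivalently, $T/\kappa_R(q)$ is the least mean square error for the vector $\widehat{bh}(q)=\sigma\hat\theta(q)$. Approximating $bh$ by $\Pi\omega$ gives the error $T/\kappa$, so $\kappa_R\ge\kappa$.

For $T\le T_0$ the quantities $\sigma$, $\mu^{-1}$ and $\nu$ in \eqref{parameters} are bounded by a constant $\Theta$ depending only on $\kappa,Y,\Delta,T_0$. If $L_0|q|>1$, the second bound follows from the first. Otherwise let $s$ be the largest dyadic number with $L_0s|q|\le1$. Since $|q|\ge1/L$, we have $L\ge L_0s$.

The real and imaginary parts of the components of $\hat\theta(q)$ have the form $(\phi,\theta)$, with $|\phi|_\infty\le1/L$ and $\Lip\phi\le|q|/L$. In \eqref{split} there are at most $C(L/s)^2$ terms and $|\lambda|_\infty\le Cs/L$, so that $|\lambda|\le C$. By \eqref{sum} and Theorem \ref{thm:reconstruction},
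\[
\frac T{\kappa_R(q)}\le C\sigma^2e_4(s)^2\le C(\Theta)\,|q|^\eta\,.\qedhere
\]
\end{proof}

\begin{corollary}[Orientational order]\label{cor:order}
For all $\kappa,Y,\Delta,T>0$,
\[
V(T):=\sup_{L,x,i}\,\E\Var\big(d_iw(x)\big)<+\infty\,,
\]
and $V(T)=O(T\log(1/T))$ as $T\to0$ with the other parameters fixed. Moreover, for every $k\in\R$, every $L$, and all $x,y\in\T_L$,
\begin{equation}\label{order}
\E\Big|\big\langle e^{\im k(d_iw(x)-d_iw(y))}\big\rangle\Big|^2\ge1-4k^2V(T)\,.
\end{equation}
\end{corollary}

\begin{proof}
The law of the disorder is invariant under translations. By Parseval's identity and Theorem \ref{thm:rigidity}, for $T\le T_0$,
\[
\E\Var\big(d_iw(x)\big)\le\frac C{L^2}\sum_{q\ne0}\frac T{\kappa_R(q)|q|^2}\le C(\kappa,Y,\Delta,T_0)\sum_{n\ge0}\min\{T,2^{-n\eta}\}\,.
\]
Here we used that there are at most $CL^2t^2$ nonzero wave vectors with $|q|\le t$. The bounds on $V$ follow. If $X$ is a real random variable and $X'$ is an independent copy, then $|\langle e^{\im X}\rangle|^2=\langle\cos(X-X')\rangle\ge1-\Var X$. This gives \eqref{order}.
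\end{proof}

\subsection{Comparison with fluid and with flat membranes}

We close with two remarks on the assumptions and on the nature of the ordered phase.

\begin{remark}
For a fluid sheet, that is, without the first term of \eqref{energy}, the Gibbs measure is Gaussian and $\omega$ only shifts its mean. Then $\kappa_R=\kappa$, and the thermal variance of the slope grows like $\log L$. For every $k\ne0$, the left-hand side of \eqref{order} tends to zero as $|x-y|\to\infty$.

If instead $Y>0$ and $\Delta=0$, the Gibbs measure is even in $w$. Since it is still the conditional law of $h$, we get $\E\Var\hat w(q)=\E|\hat h(q)|^2$, and again $\kappa_R=\kappa$. The spontaneous curvature thus acts as a field that breaks the up-down symmetry.
\end{remark}

\begin{remark}
By Lemma \ref{lem:nishimori}, the law of $w$ averaged over the disorder is that of $h$. In particular $\E\langle(d_iw(x))^2\rangle$ grows like $\log L$. Corollary \ref{cor:order} shows that this growth is entirely due to the frozen part $\langle d_iw(x)\rangle$. The order is therefore of glass type, as envisaged in \cite{RL}: the normals are locked, over arbitrary distances, to a random pattern determined by the disorder, whereas in the flat phase of \cite{NP} they would be locked to a single direction.
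\end{remark}

\end{document}
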